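# Overcoming the curse of dimensionality for semilinear PDEs with one-sided Lipschitz nonlinearities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Multilevel Picard (MLP) approximations compute point values of high-dimensional semilinear parabolic PDEs at a cost that is polynomial in the dimension and in the reciprocal of the accuracy. Their analysis requires a two-sided Lipschitz bound for the nonlinearity that is uniform in the dimension, although well-posedness requires only a one-sided bound. We prove that the one-sided bound is also sufficient for polynomial cost. The nonlinearity may be superlinear and stiff, it need not be locally Lipschitz continuous, and the solution may be unbounded. For heat equations with a nonincreasing nonlinearity the cost is polynomial in the time horizon as well. These results follow from a general theorem: every $K$-fold nested expectation with values in $[-1,1]$ and nondecreasing $1$-Lipschitz nonlinearities can be computed to accuracy $\varepsilon$ with $(2K/\varepsilon)^C$ operations, where $C$ is an absolute constant. The algorithm uses upper and lower solutions to remove the nonlinearity from most states. Its exponent is very large, and the result concerns tractability, not practical efficiency.

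**Contents.** 1 Introduction. 2 Nested expectations with monotone nonlinearities. 3 Multilevel bracketing approximations. 4 Computational complexity analysis.

## 1 Introduction

A central question in the numerical analysis of high-dimensional PDEs is which nonlinear equations can be solved without the curse of dimensionality. MLP approximations, introduced in [7, 11], answer it for semilinear heat equations with a Lipschitz continuous nonlinearity. Hutzenthaler, Jentzen, Kruse, and Nguyen [10] extended the answer to Lipschitz continuous drift and diffusion coefficients. Later work admits locally monotone coefficients [12] and gradient-dependent nonlinearities [14].

In these results the Lipschitz constant of the nonlinearity $f$ enters the error bounds exponentially (see, e.g., [10, Theorem 4.2]), so that it has to stay bounded as the dimension grows. The truncation method of [2] covers Allen–Cahn equations, but it needs solutions that are bounded uniformly in the dimension. The method of [1] for elliptic equations needs a linear damping term that dominates the Lipschitz constant.

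Existence, uniqueness, and stability, on the other hand, depend only on an upper bound for the difference quotients of $f$ (see Pardoux [15]). Strong absorption makes the equation more stable, yet it destroys the known complexity estimates. To my knowledge, no published algorithm has polynomial cost under the one-sided condition, even for $f(v)=v-v^3$ with terminal values of linear growth.

This article gives such an algorithm. The following statement is a special case of Theorem 4.3. Throughout, $\|\cdot\|$ is the Euclidean or Frobenius norm and $\|\cdot\|_r$ is the $L^r$-norm of a random variable.

**Theorem 1.1.** *Let $c,T\in(0,\infty)$. For every $d\in\mathbb N$ let $f_d\in C(\mathbb R,\mathbb R)$, $\mu_d\colon\mathbb R^d\to\mathbb R^d$, $\sigma_d\colon\mathbb R^d\to\mathbb R^{d\times d}$, and $u_d\in C^{1,2}([0,T]\times\mathbb R^d,\mathbb R)$ satisfy for all $t\in[0,T]$, $x,y\in\mathbb R^d$, and real $v\ge w$ that*

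$$f_d(v)-f_d(w)\le c(v-w),\qquad \|\mu_d(x)-\mu_d(y)\|+\|\sigma_d(x)-\sigma_d(y)\|\le c\|x-y\|,\tag{1}$$

$$|f_d(v)|+|u_d(t,x)|+\|\mu_d(0)\|+\|\sigma_d(0)\|\le cd^c(1+\|x\|+|v|)^c,\tag{2}$$

$$|u_d(T,x)-u_d(T,y)|\le cd^c(1+\|x\|+\|y\|)^c\|x-y\|,\tag{3}$$

$$\partial_tu_d+\langle\mu_d,\nabla_xu_d\rangle+\tfrac12\operatorname{tr}\big(\sigma_d\sigma_d^*\operatorname{Hess}_xu_d\big)+f_d(u_d)=0.\tag{4}$$

*Then there exist $\mathfrak c\in\mathbb R$ and a randomized algorithm which, for all $d\in\mathbb N$ and $\varepsilon\in(0,1]$, returns a random variable $U$ with $\|U-u_d(0,0)\|_2\le\varepsilon$. It uses at most $\mathfrak c\,d^{\mathfrak c}\varepsilon^{-\mathfrak c}$ evaluations of $f_d$, $u_d(T,\cdot)$, $\mu_d$, $\sigma_d$, scalar random variables, and arithmetic operations.*

The first inequality in (1) replaces the Lipschitz hypothesis of [10, Theorem 1.1]. It holds, for example, for $f_d(v)=v-v^3$, for $f_d(v)=v-d^{10}v^3$, and for $f_d(v)=-\operatorname{sgn}(v)|v|^{1/2}$. No modulus of continuity is imposed on $f_d$, and $\sigma_d$ may be degenerate. Theorem 4.3 also allows $f$ to depend on $(t,x)$ and does not require a classical solution. For constant $\mu,\sigma$ and nonincreasing $f$ it gives a cost that is polynomial in $T$.

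The main result is Theorem 4.1. It concerns the recursion

$$u(X_t)=\phi\big(X_t,\ \mathbb E[u(X_{t+1})\mid X_t]\big),\qquad t=0,\dots,K-1,$$

along an arbitrary Markov chain that can be simulated. If every $\phi(x,\cdot)$ is nondecreasing and $1$-Lipschitz and $|u|\le1$, then $u(X_0)$ can be computed to accuracy $\varepsilon$ at cost $(2K/\varepsilon)^C$. No convexity or smoothness is assumed.

Earlier bounds for such recursions are restricted in one of three ways. They treat a fixed number of nestings [17], or they require $\phi(x,\cdot)$ to be the identity up to a perturbation with Lipschitz constant $O(1/K)$ [4], or they require a strict contraction [3]. For the special case $\phi(x,z)=\max\{g(x),z\}$ of optimal stopping, Chen and Goldberg [6] obtain the cost $\exp(O(\varepsilon^{-2}))K^{O(1/\varepsilon)}$.

The proof rests on three observations.

1. Between an upper and a lower solution, the total variation of the nonlinearity along a path is bounded by the amount by which the two solutions have been pushed apart. When this amount is small, the nonlinearity can be replaced by a translation at most states. We call the remaining states *marks*.
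2. Upper and lower solutions are cheap to evaluate if they are restarted, after a bounded expected number of marks, from a less precisely computed pair. That pair must enclose the solution, but it need not be close to it.
3. These two steps give a recursion in an iteration index $n$ and a precision level $k$. The pair $(n,k)$ is built from $(n,k-1)$ and $(n-1,k+1)$. The quantity $2n+k$ decreases in both cases, while the bound on the number of marks is halved in each iteration.

Several ingredients come from earlier work. Telescoping over precision levels is the multilevel idea of Heinrich [9] and Giles [8], and its recursive use is that of MLP approximations [7, 11]. Upper and lower estimators on random trees appear in Broadie and Glasserman [5]. Rounding to a randomly shifted grid, in order to make a Monte Carlo estimate reproducible, is taken from Saks and Zhou [16] and Impagliazzo et al. [13].

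The exponent $C$ produced by the proof is astronomically large. For a moderate Lipschitz constant the method of [10] is far cheaper. Systems of equations and gradient-dependent nonlinearities are not covered.

Section 2 proves a comparison principle and a perturbation lemma. Section 3 constructs the approximations and bounds their error. Section 4 bounds their cost and applies the result to PDEs.

## 2 Nested expectations with monotone nonlinearities

This section fixes the discrete problem and establishes two tools. Lemma 2.2 compares solutions with different constraints. Lemma 2.3 controls the error caused by removing the nonlinearity at randomly chosen states.

### 2.1 Models, clamps, and comparison

**Setting 2.1.** Let $K\in\mathbb N$ and $B,\Lambda\in[1,\infty)$. Let $E$ be a measurable space which is the disjoint union of measurable sets $E_0,\dots,E_K$. Let $P$ be a Markov kernel with $P(x,E_{t+1})=1$ for $x\in E_t$, $t<K$. Let $g\colon E_K\to\mathbb R$, $\phi\colon(E\setminus E_K)\times\mathbb R\to\mathbb R$, and $u\colon E\to[-B,B]$ be measurable, and assume that

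$$0\le\phi(x,y)-\phi(x,z)\le\Lambda(y-z)\quad\text{for }y\ge z,$$

$$u=g\ \text{ on }E_K,\qquad u(x)=\phi(x,Pu(x))\ \text{ on }E\setminus E_K .$$

An *operation* is a draw from some $P(x,\cdot)$, an evaluation of $g$ or $\phi$, a draw of a uniform random number, or an arithmetic operation, comparison, or rounding of real numbers. In Sections 2 and 3 we assume that $B=\Lambda=1$.

To every state that is drawn we attach a fresh *label* $\omega$. This is a countable family of independent uniform variables on $[0,1)$, each of which is generated when it is first needed. We write $\xi=(x,\omega)$ for a labelled state and $\Xi$ for the set of labelled states with $x\notin E_K$. States in $E_K$ are called *terminal*.

Under $\mathbb E_x$, the labelled chain started at $x$ is denoted by $\xi_1,\xi_2,\dots$, and $Pv(x)=\mathbb E_x[v(\xi_1)]$. The function $Pv$ does not depend on the label at $x$. Sums $\sum_s$ along the chain run over those $s\ge1$ for which $\xi_s\in\Xi$.

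A *model* is a measurable function $\Phi\colon\Xi\times\mathbb R\to\mathbb R$ such that $\Phi(\cdot,0)$ is bounded and every $\Phi(\xi,\cdot)$ is nondecreasing and $1$-Lipschitz. In particular, $\phi$ is a model.

Write $[z]_a^b=\min\{\max\{z,a\},b\}$. A *clamp* is a model of the form $\theta(\xi,z)=[z]_{a(\xi)}^{b(\xi)}$ with $-\infty\le a\le b\le\infty$. The case $a(\xi)=b(\xi)$ is allowed. A clamp is *carried by* $M\subseteq\Xi$ if it is the identity off $M$. We write $\Phi\theta$ for composition in the real argument and often suppress $\xi$. A composition of clamps is a clamp.

For a model $\Phi$ and a clamp $\theta$, backward recursion defines a bounded function $v=v[\Phi,\theta]$ by

$$v=g\ \text{ at terminal states},\qquad v(\xi)=\Phi\big(\xi,\theta(\xi,Pv(x))\big)\ \text{ on }\Xi .$$

We call $c=Pv$ its *continuation value* and $z=\theta(c)$ its *input*. If $\theta$ is the same for two solutions, then a uniform bound for the difference of the solutions also bounds the differences of their continuation values and of their inputs.

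**Lemma 2.2 (Comparison).** *Let $\Phi$ be a model, let $\theta,\theta'$ be clamps, and let $D\ge0$. Let $(v,c,z)$ and $(v',c',z')$ belong to $(\Phi,\theta)$ and $(\Phi,\theta')$. If $\theta'(c+D)\le z+D$ on $\Xi$, then $v'\le v+D$, $c'\le c+D$, and $z'\le z+D$. If $\theta'(c-D)\ge z-D$ on $\Xi$, then $v'\ge v-D$, $c'\ge c-D$, and $z'\ge z-D$.*

*Proof of Lemma 2.2.* Suppose that $v'\le v+D$ at time $t+1$, which is true for $t+1=K$. At time $t$ we then have $c'\le c+D$. Hence $z'\le\theta'(c+D)\le z+D$ and $v'\le\Phi(z+D)\le v+D$. The second assertion is symmetric. ∎

### 2.2 Perturbation analysis for thinned models

Let $\Phi$ be a model, let $\delta>0$, and let $\alpha\le\beta$ be bounded measurable functions on $\Xi$. Let $\omega^*$ be a component of the label on which $\Phi$, $\alpha$, and $\beta$ do not depend. At a given $\xi$ the function $\psi(z)=\Phi(z)-z$ is nonincreasing and $1$-Lipschitz. Put

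$$\pi=\min\Big\{1,\frac{\psi(\alpha)-\psi(\beta)}{\delta}\Big\},\qquad \mathfrak h(z)=\psi\big([z]_\alpha^\beta\big)-\psi(\beta),$$

and let $\mathfrak h_\delta$ be the piecewise linear interpolant of $\mathfrak h$ on $\delta\mathbb Z$. The *thinning* of $\Phi$ with unit $\delta$ on $[\alpha,\beta]$ is

$$\Phi'(z)=\begin{cases}\Phi(z)&\text{if }\pi=1,\\ z+\psi(\beta)+\pi^{-1}\mathfrak h_\delta(z)&\text{if }\omega^*<\pi<1,\\ z+\psi(\beta)&\text{if }\omega^*\ge\pi.\end{cases}\tag{5}$$

We say that $\xi$ is *retained* if $\omega^*<\pi$.

If $\pi<1$, then $\mathfrak h$ is nonincreasing with values in $[0,\pi\delta]$. For $0<\pi<1$ the slopes of $\pi^{-1}\mathfrak h_\delta$ therefore lie in $[-1,0]$, so $\Phi'$ is a model. At states that are not retained, $\Phi'$ is a translation. If $\Phi(\xi,\cdot)$ is already a translation, then $\pi=0$ and $\Phi'(\xi,\cdot)=\Phi(\xi,\cdot)$.

**Lemma 2.3 (Thinning).** *Let $\theta$ be a clamp, which may depend on $\omega^*$. Assume that the input of $v[\Phi,\theta]$ lies in $[\alpha,\beta]$ everywhere on $\Xi$. Then $|v[\Phi',\theta]-v[\Phi,\theta]|\le3\delta$.*

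*Proof of Lemma 2.3.* Let $\Phi^\circ=\Phi$ where $\pi=1$, and let $\Phi^\circ(z)=z+\psi(\beta)+\mathfrak h(z)$ elsewhere. This model agrees with $\Phi$ on $[\alpha,\beta]$, so $v[\Phi,\theta]=v[\Phi^\circ,\theta]$. Moreover, $|\Phi'-\Phi^\circ|\le\delta$.

Let $\mathbb E^*$ denote integration over $\omega^*$ alone. We claim that for all $y\in\mathbb R$

$$\mathbb E^*\big[\Phi'\theta(y+2\delta)-\Phi^\circ\theta(y)\big]\le2\delta,\qquad \mathbb E^*\big[\Phi'\theta(y-2\delta)-\Phi^\circ\theta(y)\big]\ge-2\delta.\tag{6}$$

This is clear if $\pi=1$. Let $\pi<1$ and $\Delta=\Phi'(y+2\delta)-\Phi^\circ(y)$. Then $\Delta\ge\delta$, and

$$\mathbb E^*[\Delta]=2\delta+\mathfrak h_\delta(y+2\delta)-\mathfrak h(y)\le2\delta$$

because $\mathfrak h$ is nonincreasing.

It remains to show that the first integrand in (6) is at most $\Delta$ for every value of $\omega^*$. If the interval of $\theta$ meets $[y,y+2\delta]$, then $\theta(y+2\delta)\le y+2\delta$ and $\theta(y)\ge y$, and the bound follows from monotonicity. Otherwise $\theta(y+2\delta)=\theta(y)$, and the integrand is at most $\delta\le\Delta$.

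The second inequality in (6) follows in the same way with $\Delta=\Phi'(y-2\delta)-\Phi^\circ(y)$, for which $\Delta\le-\delta$ and $\mathbb E^*[\Delta]\ge-2\delta$.

Continuation values do not depend on the current label. Hence (6) and backward induction show that the two continuation values differ by at most $2\delta$. Together with $|\Phi'-\Phi^\circ|\le\delta$ this gives the assertion. ∎

## 3 Multilevel bracketing approximations

Subsection 3.1 defines a two-parameter family of models together with upper and lower solutions. Subsections 3.2 and 3.3 show that these models are consistent and have few marks. Subsections 3.4 and 3.5 construct Monte Carlo estimators for the upper and lower solutions.

### 3.1 Mathematical description of the approximations

**Setting 3.1.** Assume Setting 2.1 with $B=\Lambda=1$. Let

$$q=2^{-17},\qquad \eta_k=64^{-k},\qquad \delta_k=2^7\eta_k,\qquad \lambda_k=4\delta_k\qquad(k\in\mathbb Z).$$

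Name the components of a label $\omega^{\mathrm c}_{n,k},\omega^{\mathrm t}_{n,k},\omega^{+}_{n,k},\omega^{-}_{n,k}$. The following objects are defined for $(n,k)\in\mathbb N_0^2$ in lexicographic order.

**(a) Start.** For $k\ge1$ let $\Phi_{0,k}=\phi$ and $M_{0,k}=\Xi$. For all $n$ let

$$\Phi_{n,0}=\phi,\quad M_{n,0}=Q_{n,0}=\emptyset,\quad\theta^\pm_{n,0}=\mathrm{id},\quad a_{n,0}=-1,\quad b_{n,0}=1.$$

The elements of $M_{n,k}$ are the *marks*.

**(b) Upper and lower solutions.** For $k\ge1$ define the set of *cuts* by

$$Q_{n,k}=Q_{n,k-1}\cup\{\xi\in M_{n,k}\colon\omega^{\mathrm c}_{n,k}<q\}.$$

Let $\theta^\pm_{n,k}$ be the clamps carried by $Q_{n,k}$ which are constant there, with the values

$$\theta^+_{n,k}=b_{n,k-1}+\lambda_{k-1},\qquad\theta^-_{n,k}=a_{n,k-1}-\lambda_{k-1}.$$

For $k\ge0$ let $v^\pm_{n,k}=v[\Phi_{n,k},\theta^\pm_{n,k}]$, with continuation values $c^\pm_{n,k}$ and inputs $z^\pm_{n,k}$.

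**(c) Rounded bounds.** For $k\ge1$ let $m^\pm_{n,k}$ be measurable functions on $E\setminus E_K$ with

$$|m^\pm_{n,k}-c^\pm_{n,k}|\le\eta_k.\tag{7}$$

Let $r^\pm_{n,k}(\xi)$ be the smallest point of the grid $\eta_k(\mathbb Z+\omega^\pm_{n,k})$ which is at least $m^\pm_{n,k}(x)$. Put

$$(a_{n,k},b_{n,k})=\begin{cases}(z^-_{n,k},\ z^+_{n,k})&\text{on }Q_{n,k},\\(r^-_{n,k}-2\eta_k,\ r^+_{n,k}+\eta_k)&\text{off }Q_{n,k}.\end{cases}$$

**(d) Next iteration.** For $k\ge1$ let $\Phi'$ be the thinning of $\Phi_{n,k+1}$ with unit $\delta_k$ and label component $\omega^{\mathrm t}_{n+1,k}$ on the interval

$$[a_{n,k+1}-3\eta_{k+1},\ b_{n,k+1}+3\eta_{k+1}].\tag{8}$$

Let

$$M_{n+1,k}=M_{n+1,k-1}\cup Q_{n,k+1}\cup\{\text{retained states}\}.$$

Let $\chi_{n+1,k}$ be the clamp which has the interval $[a_{n,k+1},b_{n,k+1}]$ on $M_{n+1,k}$ and is the identity elsewhere. Put $\Phi_{n+1,k}=\Phi'\chi_{n+1,k}$.

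The inequality $a_{n,k}\le b_{n,k}$, which (d) requires, follows from Lemma 3.2(iii) within the same induction.

The functions $m^\pm_{n,k}$ will be the means of the estimators of Subsection 3.5. Lemmas 3.2–3.4 hold for every choice that satisfies (7). Any initial segment of such choices can be continued by $m^\pm=c^\pm$. The lemmas are therefore available at $(n,k)$ as soon as the estimators for all earlier pairs have been constructed.

The following facts are immediate from the definitions and induction. For all $n,k\ge0$,

$$z^-_{n,k}-3\eta_k\le a_{n,k}\le z^-_{n,k},\qquad z^+_{n,k}\le b_{n,k}\le z^+_{n,k}+3\eta_k.\tag{9}$$

For $k\ge1$ the model $\Phi_{n,k}$ is a translation off $M_{n,k}$, and $\Phi_{n+1,k}=\Phi_{n,k+1}$ off $M_{n,k+1}$. Moreover, for $k\ge1$,

$$Q_{n,k}\subseteq M_{n,k}\subseteq M_{n,k+1},\qquad Q_{n,k+1}\subseteq M_{n+1,k}\subseteq M_{n,k+1}.\tag{10}$$

Finally, membership in $M_{n,k}$ does not depend on $\omega^{\mathrm c}_{n,k}$.

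### 3.2 Consistency properties

**Lemma 3.2 (Consistency).** *Assume Setting 3.1. Then the following hold for all $n,k\ge0$.*

1. *(i) $|v[\Phi_{n,k},\mathrm{id}]-u|\le\lambda_k$.*
2. *(ii) If the clamp $\theta$ is carried by $M_{n,k}$, then $|v[\Phi_{n,k},\theta]-v[\Phi_{n,k+1},\theta]|\le\lambda_k$.*
3. *(iii) $z^-_{n,k}\le Pv[\Phi_{n,k},\mathrm{id}]\le z^+_{n,k}$ and $v^-_{n,k}\le v[\Phi_{n,k},\mathrm{id}]\le v^+_{n,k}$.*
4. *(iv) Each of $v^\pm_{n,k}$, $c^\pm_{n,k}$, $z^\pm_{n,k}$ changes by at most $4\lambda_k$ when $k$ is replaced by $k+1$.*
5. *(v) If $k\ge1$ and the clamp $\theta$ is carried by $M_{n+1,k}$, then the input of $v[\Phi_{n,k+1},\chi_{n+1,k}\theta]$ lies in the interval (8), and*
$$\big|v[\Phi_{n+1,k},\theta]-v[\Phi_{n,k+1},\chi_{n+1,k}\theta]\big|\le3\delta_k.$$

*Proof of Lemma 3.2.* Items (i) and (ii) are trivial for $n=0$. Assume that they hold for some $n$ and all $k$. We prove (iii)–(v) for $n$, and then (i) and (ii) for $n+1$.

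*Item (iii).* For $k=0$ all inequalities are equalities. If (iii) holds for $k$, then (9) and (ii) give

$$b_{n,k}+\lambda_k\ge Pv[\Phi_{n,k},\mathrm{id}]+\lambda_k\ge Pv[\Phi_{n,k+1},\mathrm{id}].$$

Lemma 2.2 with $D=0$ yields the upper bounds for $k+1$. The lower bounds are symmetric.

*Item (iv).* Let $(\tilde v,\tilde c,\tilde z)$ belong to $(\Phi_{n,k+1},\theta^+_{n,k})$. By (ii), these functions are within $\lambda_k$ of $(v^+_{n,k},c^+_{n,k},z^+_{n,k})$. By (9), the value of $\theta^+_{n,k+1}$ on $Q_{n,k+1}$ therefore lies in $[\tilde z,\tilde z+2\lambda_k+3\eta_k]$. Off $Q_{n,k+1}$ both $\theta^+_{n,k}$ and $\theta^+_{n,k+1}$ are the identity. Lemma 2.2 shows that $(v^+_{n,k+1},c^+_{n,k+1},z^+_{n,k+1})$ is within $2\lambda_k+3\eta_k$ of $(\tilde v,\tilde c,\tilde z)$. Since $3\eta_k\le\lambda_k$, this proves (iv) for the sign $+$. The other sign is symmetric.

*Item (v).* Let $D=3\eta_{k+1}$. On $M_{n+1,k}$ we have

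$$\chi_{n+1,k}\theta\le b_{n,k+1}\le z^+_{n,k+1}+D.$$

Off $M_{n+1,k}$ both $\chi_{n+1,k}\theta$ and $\theta^+_{n,k+1}$ are the identity, by (10). Lemma 2.2 shows that the input in question is at most $z^+_{n,k+1}+D\le b_{n,k+1}+D$. The lower bound is symmetric. Since $v[\Phi_{n+1,k},\theta]=v[\Phi',\chi_{n+1,k}\theta]$, Lemma 2.3 gives the remaining claim.

*Item (i) for $n+1$.* The case $k=0$ is trivial, so let $k\ge1$. By (iii) and (9), the clamp $\chi_{n+1,k}$ does not move the continuation value of $v[\Phi_{n,k+1},\mathrm{id}]$. Hence $v[\Phi_{n,k+1},\chi_{n+1,k}]=v[\Phi_{n,k+1},\mathrm{id}]$. Items (v) and (i) now bound the error by $3\delta_k+\lambda_{k+1}\le\lambda_k$.

*Item (ii) for $n+1$.* For $k=0$ we have $\theta=\mathrm{id}$, and the claim follows from (i). Let $k\ge1$, write $\chi=\chi_{n+1,k}$ and $\chi'=\chi_{n+1,k+1}$, and consider

$$w_1=v[\Phi_{n+1,k},\theta],\qquad w_2=v[\Phi_{n,k+1},\chi\theta],\qquad w_3=v[\Phi_{n,k+2},\chi\theta],$$

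$$w_4=v[\Phi_{n,k+2},\chi'\theta],\qquad w_5=v[\Phi_{n+1,k+1},\theta].$$

Item (v) gives $|w_1-w_2|\le3\delta_k$ and $|w_4-w_5|\le3\delta_{k+1}$. Item (ii) and (10) give $|w_2-w_3|\le\lambda_{k+1}$.

To compare $w_3$ and $w_4$, put $D=7\lambda_{k+1}$. By (iv) and (9), the endpoints of $[a_{n,k+1},b_{n,k+1}]$ and $[a_{n,k+2},b_{n,k+2}]$ differ by at most $5\lambda_{k+1}$. Let $c,z$ be the continuation value and the input of $w_3$. The input of $w_2$ lies in (8), so

$$a_{n,k+2}-D\le z\le b_{n,k+2}+D.$$

We check that $\chi'\theta(c+D)\le z+D$ everywhere.

- On $M_{n+1,k}$ we have $\chi'\theta(c+D)\le\chi'(\theta(c)+D)\le\chi\theta(c)+D=z+D$.
- On $M_{n+1,k+1}\setminus M_{n+1,k}$ we have $\theta=\mathrm{id}$, $z=c$, and $c+D\ge a_{n,k+2}$. Hence $\chi'(c+D)\le z+D$.
- At all other states every clamp involved is the identity.

The reverse inequality with $-D$ is symmetric, so Lemma 2.2 gives $|w_3-w_4|\le D$. Altogether,

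$$|w_1-w_5|\le3\delta_k+8\lambda_{k+1}+3\delta_{k+1}=3\delta_k+35\delta_{k+1}\le\lambda_k.\qquad∎$$

### 3.3 Recursive bounds for the number of marks

**Lemma 3.3 (Marks and width).** *Assume Setting 3.1 and let $N_{n,k}=K2^{7k-n}$. Then for all $n\ge0$, $k\ge1$, $x\in E\setminus E_K$ it holds that*

$$\mathbb E_x\sum_s\mathbb 1_{M_{n,k}}(\xi_s)\le N_{n,k},\qquad |c^\pm_{n,k}(x)-Pu(x)|\le9K2^{k-n}+\lambda_k.\tag{11}$$

*Proof of Lemma 3.3.* The first bound is clear for $n=0$. Assume that it holds for some $n$ and all $k$. Define

$$\ell_k=(z^+_{n,k}-z^-_{n,k})-(v^+_{n,k}-v^-_{n,k}),\qquad \iota_k=(z^+_{n,k}-z^-_{n,k})-(c^+_{n,k}-c^-_{n,k}).$$

With $\psi=\Phi_{n,k}-\mathrm{id}$ we have $\ell_k=\psi(z^-_{n,k})-\psi(z^+_{n,k})\ge0$. The function $\iota_k$ vanishes off $Q_{n,k}$. Telescoping along the chain gives

$$(c^+_{n,k}-c^-_{n,k})(x)+\mathbb E_x\sum_s\ell_k(\xi_s)=\mathbb E_x\sum_s\iota_k(\xi_s).\tag{12}$$

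On $Q_{n,j}\setminus Q_{n,j-1}$, where $1\le j\le k$, we have $z^\pm_{n,j-1}=c^\pm_{n,j-1}$. On this set Lemma 3.2(iv) therefore gives

$$\iota_k\le16\sum_{l\ge j-1}\lambda_l\le18\lambda_{j-1}.$$

The expected number of visits to this set is at most $qN_{n,j}$. Since $\lambda_{j-1}N_{n,j}$ doubles when $j$ increases by one, the right-hand side of (12) is at most

$$18q\sum_{j=1}^k\lambda_{j-1}N_{n,j}\le36q\,\lambda_{k-1}N_{n,k}=9K2^{k-n}.\tag{13}$$

Both terms on the left of (12) are nonnegative. Items (i) and (iii) of Lemma 3.2 now yield the second bound in (11) for $n$.

We turn to the first bound for $n+1$ and use induction on $k$, starting from $M_{n+1,0}=\emptyset$. The expected number of visits to $Q_{n,k+1}$ is at most $2qN_{n,k+1}$.

By (9), the endpoints of (8) are within $6\eta_{k+1}$ of $z^\pm_{n,k+1}$. The retention probability in step (d) thus satisfies

$$\pi\le\delta_k^{-1}\big(\ell_{k+1}+12\eta_{k+1}\mathbb 1_{M_{n,k+1}}\big).$$

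By (12) and (13), the expected number of retained states is at most $(144q+12\cdot2^{-13})N_{n,k+1}$. Since $N_{n,k+1}=256N_{n+1,k}$, the expected number of visits to $M_{n+1,k}$ is at most

$$\big(2^{-7}+256\cdot146\,q+\tfrac38\big)N_{n+1,k}\le N_{n+1,k}.\qquad∎$$

### 3.4 Error bounds for idealized estimators

Fix $n\ge0$ and $k\ge1$. We construct an estimator for $\bar c=c^+_{n,k}$ and write $\bar v=v^+_{n,k}$. The construction for $c^-_{n,k}$ is the same, with $a$ and $\theta^-$ in place of $b$ and $\theta^+$. In this subsection the estimator may *request* the exact values $r^\pm_{n',k'}(\xi)$ for earlier pairs $(n',k')$.

Fix absolute constants $H,J\in\mathbb N$ such that

$$7(1-q)^{H/2}+\frac{12}{q\sqrt J}\le2^{-17}.\tag{14}$$

**Steps.** For $0\le i\le n$ let $(\Phi^i,M^i)=(\Phi_{n-i,k+i},M_{n-i,k+i})$. For $i>n$ let $(\Phi^i,M^i)=(\phi,\Xi)$. The sets $M^i$ increase with $i$. Off $M^i$ write $\Phi^i(\xi,z)=z+\beta^i(\xi)$.

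An *$i$-step* from $x$ runs the labelled chain until the first time $\rho\ge1$ at which $\xi_\rho$ lies in $M^i$ or is terminal. Its *drift* is $S^i=\sum_{0<s<\rho}\beta^i(\xi_s)$.

For $i\ge n$ an $i$-step is a single transition. In general, an $(i-1)$-step consists of $\nu$ consecutive $i$-steps with endpoints $\zeta_1,\dots,\zeta_\nu$, and it is simulated in this way. For $1\le i\le n$ we have $Q_{n-i,k+i}\subseteq M^{i-1}$, and each point of $M^i$ is a cut with conditional probability at least $q$. Hence for all $i\ge1$

$$\mathbb P(\nu>l)\le(1-q)^l.\tag{15}$$

**Control variates.** Let $\tau_i=\lambda_{k-1-i}$ and $j=k-1-i$. If $j\ge1$, put $V^i=\Phi_{n,j}(b_{n,j})$ on $\Xi$ and $V^i=g$ at terminal states. If $j\le0$, put $V^i=0$. Define

$$F^i(x)=\mathbb E_x[S^i+V^i(\xi_\rho)],$$

where the expectation refers to an $i$-step. For $i^*=\max\{n,k-1\}$ we have $F^{i^*}=0$.

Let $\hat F^{i^*}=0$. For $i=i^*,\dots,1$ let $\hat F^{i-1}(x)$ be the average of $J$ independent copies of

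$$\hat F^i(x)+\sum_{l=1}^{\nu-1}\big(\hat F^i+\beta^{i-1}-V^i\big)(\zeta_l)+(V^{i-1}-V^i)(\zeta_\nu).\tag{16}$$

Every call of $\hat F^i$ uses fresh randomness and ignores the label of its argument.

**Nested averages.** Let $\tilde c_0=\hat F^0$. For $h=1,\dots,H$ let $\tilde c_h(x)$ be the average of $J$ independent copies of

$$\hat F^0(x)+\tilde v_{h-1}(\xi_\rho)-V^0(\xi_\rho),$$

where $\xi_\rho$ is the endpoint of a $0$-step from $x$ and

$$\tilde v_{h-1}=\begin{cases}g&\text{at terminal states},\\ \Phi_{n,k}(b_{n,k-1}+\lambda_{k-1})&\text{on }Q_{n,k},\\ \Phi_{n,k}(\tilde c_{h-1})&\text{elsewhere}.\end{cases}$$

**Lemma 3.4 (Idealized error).** *For all $x\in E\setminus E_K$ it holds that $\|\tilde c_H(x)-\bar c(x)\|_2\le\eta_k/4$.*

*Proof of Lemma 3.4.* We first bound the terms in (16). Let $\theta^0=\theta^+_{n,k}$. Let $\theta^i=\chi_{n-i+1,k+i-1}\theta^{i-1}$ for $1\le i\le n$, and let $\theta^i=\theta^n$ for $i>n$. Then $\theta^i$ is carried by $M^i$.

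Put $v^i=v[\Phi^i,\theta^i]$, so that $v^0=\bar v$. Lemma 3.2(v) gives

$$|v^i-\bar v|\le3\sum_{l\ge k}\delta_l\le\lambda_k.\tag{17}$$

Off $M^i$ we have $v^i=Pv^i+\beta^i$. Consequently,

$$Pv^i(x)=\mathbb E_x[S^i+v^i(\xi_\rho)].\tag{18}$$

Lemma 3.2(iv), (9), and $|v^+_{n,0}|=|u|\le1$ give $|V^i-\bar v|\le5\tau_i$. Together with (17) and (18) this shows that $|F^i-\bar c|\le6\tau_i$. Off $M^{i-1}$, (17) also gives $|\bar c+\beta^{i-1}-\bar v|\le2\lambda_k$. We conclude that

$$|F^i+\beta^{i-1}-V^i|\le12\tau_i\ \text{ on }\Xi\setminus M^{i-1},\qquad|V^{i-1}-V^i|\le6\tau_i.\tag{19}$$

Next we show, by downward induction on $i$, that

$$\mathbb E[\hat F^i(x)]=F^i(x),\qquad\|\hat F^i(x)-F^i(x)\|_2\le\tau_i.\tag{20}$$

Let $S^i_1,\dots,S^i_\nu$ be the drifts of the $i$-steps that form an $(i-1)$-step. Since $\beta^{i-1}=\beta^i$ off $M^i$,

$$S^{i-1}=\sum_{l=1}^\nu S^i_l+\sum_{l=1}^{\nu-1}\beta^{i-1}(\zeta_l).$$

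The event $\{\nu\ge l\}$ is determined by the first $l-1$ of these steps. Therefore

$$\mathbb E_x\sum_{l=1}^\nu\big(S^i_l+V^i(\zeta_l)\big)=F^i(x)+\mathbb E_x\sum_{l=1}^{\nu-1}F^i(\zeta_l).$$

These two identities show that (16) has mean $F^{i-1}(x)$. By (15), (19), and the induction hypothesis, its $L^2$-distance from the constant $F^i(x)$ is at most

$$\tau_i+13\tau_i\sum_{l\ge1}(1-q)^{l/2}+6\tau_i\le27\tau_i/q.$$

By (14), the average of $J$ copies has standard deviation at most $\tau_i/64=\tau_{i-1}$. This proves (20).

Finally, let $e_h=\sup_x\|\tilde c_h(x)-\bar c(x)\|_2$. Then $e_0\le7\tau_0$. By (18) with $i=0$, the variable $\hat F^0(x)+(\bar v-V^0)(\xi_\rho)$ has mean $\bar c(x)$, and its standard deviation is at most $6\tau_0$.

At terminal states and at cuts we have $\tilde v_{h-1}=\bar v$, and $\xi_\rho$ is such a state with probability at least $q$. Since $\Phi_{n,k}$ is $1$-Lipschitz, it follows that

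$$e_h\le(1-q)^{1/2}e_{h-1}+6\tau_0J^{-1/2}.$$

By (14), $e_H\le2^{-17}\tau_0=\eta_k/4$. ∎

### 3.5 Error bounds for implementable estimators

Write $(n',k')\preceq(n,k)$ if $n'\le n$ and $n'+k'\le n+k$. The *gap* of such a pair is

$$\gamma=(2n+k)-(2n'+k')=(n-n')+(n+k-n'-k').$$

At most $\gamma+1$ pairs have gap $\gamma$.

Each value $r^\pm_{n',k'}(\xi)$ is requested at most once at a given state and is then stored. We now allow the answers to be wrong, provided that they do not use label components other than $\omega^\pm_{n',k'}$. The formulas of Setting 3.1 are then applied to the answers as they stand.

**Lemma 3.5 (Number of requests).** *There is an absolute constant $R\ge2$ with the following property. However the requests are answered, a run of $\tilde c_H$ requests only pairs $(n',k')\preceq(n,k)$ with gap at least one. The expected number of requests with gap $\gamma$ is at most $R^\gamma$. The expected number of other operations is at most $R^{2n+k}$.*

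*Proof of Lemma 3.5.* Induction in Setting 3.1 shows the following at any fixed state.

- Evaluating $\Phi_{n',k'}$, or deciding membership in $M_{n',k'}$ or $Q_{n',k'}$, requires only pairs $\preceq(n'-1,k'+1)$.
- Evaluating $a_{n',k'}$ and $b_{n',k'}$ requires only pairs $\preceq(n',k')$.

By (5), each of these tasks reduces to a bounded number of tasks for $(n'-1,k'+1)$ and $(n',k'-1)$. Given the requested values, it therefore takes at most $R_0^{2n'+k'+1}$ operations for an absolute constant $R_0$.

At the end of an $i$-step the algorithm may need $V^i$, which involves only gaps $\ge i+1$. If $1\le i\le n$, it may also need $\beta^{i-1}$ and membership in $M^{i-1}$, which involve only gaps $\ge i$. If $i=0$, it may need $\Phi_{n,k}$, $Q_{n,k}$, and $b_{n,k-1}$, which involve only gaps $\ge1$. Thus a request with gap $\gamma$ occurs only at the end of an $i$-step with $i\le\gamma$, and $\gamma\ge1$.

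Let $f_i$ be the expected number of calls of $\hat F^i$, and let $s_i$ be the expected number of $i$-steps. Both $f_0$ and $s_0$ are bounded in terms of $H$ and $J$. The bound (15) uses only the label components $\omega^{\mathrm c}$, so it holds for arbitrary answers. Hence

$$f_i\le(J/q)f_{i-1},\qquad s_i\le s_{i-1}/q+Jf_i .$$

It follows that $s_i\le R_1^{i+1}$ for an absolute constant $R_1$.

The expected number of requests with gap $\gamma$ is thus at most $2(\gamma+1)\sum_{i\le\gamma}R_1^{i+1}$. Only indices $i\le n+k$ occur. Both assertions follow for a sufficiently large absolute constant $R$. ∎

We now define the estimators $\hat c^\pm_{n,k}$ in lexicographic order. Let $\hat c^\pm_{n,0}=0$. For $k\ge1$ compute $\hat c^\pm_{n,k}(x)$ as follows.

1. Run $\tilde c_H(x)$ for the given sign. Answer a request for $r^\pm_{n',k'}(\xi)$ with gap $\gamma$ by averaging $L_\gamma=\lceil2^{84}(2R)^{2\gamma}\rceil$ independent runs of $\hat c^\pm_{n',k'}$ at the underlying state, and rounding the average up to the grid $\eta_{k'}(\mathbb Z+\omega^\pm_{n',k'})$. Call the result of the run $\check c$.
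2. Let $A$ be the average of $J$ independent runs of $\hat c^\pm_{n,k-1}(x)$. Return $[\check c\,]_{A-5\lambda_{k-1}}^{A+5\lambda_{k-1}}$.

In Setting 3.1 we take $m^\pm_{n,k}(x)=\mathbb E[\hat c^\pm_{n,k}(x)]$.

**Proposition 3.6 (Error estimate).** *For all $n,k\ge0$ and $x\in E\setminus E_K$ it holds that $\|\hat c^\pm_{n,k}(x)-c^\pm_{n,k}(x)\|_2\le\eta_k$. In particular, (7) holds.*

*Proof of Proposition 3.6.* For $k=0$ the claim is $|Pu|\le1$. Let $k\ge1$, and assume the claim for all earlier pairs.

Consider a request with gap $\gamma$. The average formed in step 1 has mean $m^\pm_{n',k'}$ and standard deviation at most $\eta_{k'}L_\gamma^{-1/2}$. The component $\omega^\pm_{n',k'}$ of the label has not been used before this request. A uniformly shifted grid of mesh $\eta$ separates two numbers $y,y'$ with probability at most $|y-y'|/\eta$. Conditionally on the past, the answer is therefore wrong with probability at most $L_\gamma^{-1/2}$.

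Couple the run with the idealized run until the first wrong answer. By Lemma 3.5,

$$\mathbb P\big(\check c\ne\tilde c_H(x)\big)\le\sum_{\gamma\ge1}R^\gamma L_\gamma^{-1/2}\le2^{-42}.$$

By Lemma 3.2(iv) and the induction hypothesis, $|\mathbb E[A]-c^\pm_{n,k}(x)|\le5\lambda_{k-1}$. If the interval in step 2 were centred at $\mathbb E[A]$, it would therefore contain $c^\pm_{n,k}(x)$. Moving its centre to $A$ changes the output by at most $|A-\mathbb E[A]|$. Hence

$$|\hat c^\pm_{n,k}(x)-c^\pm_{n,k}(x)|\le\min\big\{|\check c-c^\pm_{n,k}(x)|,\,10\lambda_{k-1}\big\}+|A-\mathbb E[A]|.$$

By Lemma 3.4 and (14), the $L^2$-norm of the right-hand side is at most

$$\eta_k/4+10\cdot2^{-21}\lambda_{k-1}+\eta_{k-1}J^{-1/2}\le\eta_k.\qquad∎$$

## 4 Computational complexity analysis

Subsection 4.1 combines Lemma 3.3, Lemma 3.5, and Proposition 3.6 to prove the main result. Subsection 4.2 applies it to a monotone time discretization of semilinear PDEs.

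### 4.1 Complexity analysis for nested expectations

**Theorem 4.1.** *There exist an absolute constant $C$ and a randomized algorithm with the following property. Assume Setting 2.1, and let $x\in E_0$ and $\varepsilon\in(0,1]$. Given $K,B,\Lambda,x,\varepsilon$, the algorithm returns a random variable $U$ with $\|U-u(x)\|_2\le\varepsilon$, and it performs at most*

$$\big(2KB\Lambda^K/\varepsilon\big)^C$$

*operations.*

*Proof of Theorem 4.1.* First let $B=\Lambda=1$. Let $W_h$ be the supremum of the expected cost of $\hat c^\pm_{n,k}(y)$ over all states $y$, both signs, and all pairs with $k\ge1$ and $2n+k=h$. Lemma 3.5 and the choice of $L_\gamma$ give an absolute constant $R_2$ such that

$$W_h\le R_2^h+\sum_{\gamma=1}^{h-1}R_2^\gamma\,W_{h-\gamma}.$$

By induction, $W_h\le(2R_2)^h$. Choose

$$k=\lceil\log_{64}(2052/\varepsilon)\rceil,\qquad n=k+\lceil\log_2(36K/\varepsilon)\rceil .$$

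Lemma 3.3 and Proposition 3.6 give

$$\big\|\phi\big(x,\hat c^+_{n,k}(x)\big)-u(x)\big\|_2\le9K2^{k-n}+\lambda_k+\eta_k\le\varepsilon/2.$$

The expected cost of this estimator is at most $W=(2K/\varepsilon)^{C_0}$ for an absolute constant $C_0$.

To obtain a deterministic bound, stop the computation and return $0$ if it exceeds $4W/\varepsilon^2$ operations. By Markov's inequality this happens with probability at most $\varepsilon^2/4$. Since $|u|\le1$, the mean square error remains below $\varepsilon^2$.

For general $B$ and $\Lambda$, replace $u$ on $E_t$ by $B^{-1}\Lambda^{t-K}u$. This function is bounded by one. It solves the recursion with the terminal value $g/B$ and the nondecreasing $1$-Lipschitz maps

$$z\mapsto B^{-1}\Lambda^{t-K}\phi\big(y,B\Lambda^{K-t-1}z\big),\qquad y\in E_t.$$

It suffices to compute it to accuracy $\varepsilon/(B\Lambda^K)$. ∎

**Remark 4.2.** (a) The factor $\Lambda^K$ cannot be omitted. Let $\phi(x,z)=[2z]_{-1}^1$, and let the chain be deterministic except for its last transition, which produces a terminal value in $\{-1,1\}$ with mean $\pm2^{-K}$. Then $u=\pm1$ on $E_0$, and distinguishing the two signs requires a number of samples of order $4^K$.

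(b) Let $|u|\le B$ solve the stationary equation $u(x)=\phi(x,\alpha Pu(x))$, where $\alpha\in(0,1)$ and $\phi(x,\cdot)$ is nondecreasing and $1$-Lipschitz. Truncation after $K$ steps with terminal value zero changes $u$ by at most $\alpha^KB$. Theorem 4.1 therefore gives a cost that is polynomial in $B/\varepsilon$ and $1/(1-\alpha)$, with an absolute exponent. The method of [3] also covers vector-valued Bellman equations, but its exponent may become arbitrarily large as $\alpha\to1$.

### 4.2 Complexity analysis for semilinear PDEs

In this subsection the operations also include evaluations of $\mu,\sigma,f,g$, square roots, and draws of standard normal variables.

**Theorem 4.3.** *For all $\kappa,p\in[1,\infty)$ there exist $C\in\mathbb R$ and a randomized algorithm with the following property. Let $d\in\mathbb N$, $D\ge\max\{2,d\}$, $T\in(0,D]$, $x_0\in\mathbb R^d$. Let $\mu\colon\mathbb R^d\to\mathbb R^d$, $\sigma\colon\mathbb R^d\to\mathbb R^{d\times d}$, $f\colon[0,T]\times\mathbb R^d\times\mathbb R\to\mathbb R$, and $u\colon[0,T]\times\mathbb R^d\to\mathbb R$ be measurable, and put $g=u(T,\cdot)$. Assume for all $s,t\in[0,T]$, $x,y\in\mathbb R^d$, and real $v\ge w$ that*

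$$T\|\mu(x)-\mu(y)\|\le\kappa\|x-y\|,\qquad T\|\sigma(x)-\sigma(y)\|^2\le\kappa\|x-y\|^2,$$

$$T\big(f(t,x,v)-f(t,x,w)\big)\le\kappa(v-w),\qquad\|x_0\|+\|\mu(0)\|+\|\sigma(0)\|\le D,$$

$$|f(t,x,v)|+|u(t,x)|\le D(1+\|x\|+|v|)^p,$$

$$|f(t,x,v)-f(s,y,v)|+|g(x)-g(y)|\le D(1+\|x\|+\|y\|+|v|)^p\big(|t-s|^{1/2}+\|x-y\|\big).$$

*Let $X$ solve $dX_t=\mu(X_t)\,dt+\sigma(X_t)\,dW_t$ with $X_0=x_0$, and assume that*

$$Z_t=u(t,X_t)+\int_0^tf\big(s,X_s,u(s,X_s)\big)\,ds,\qquad t\in[0,T],$$

*is a martingale. Then for every $\varepsilon\in(0,1]$ the algorithm returns $U$ with $\|U-u(0,x_0)\|_2\le\varepsilon$ after at most $(D/\varepsilon)^C$ operations.*

The martingale hypothesis holds for classical solutions. It also holds for solutions of the stochastic fixed-point equation used in [10]. If $\mu$ and $\sigma$ are constant and $f$ is nonincreasing in $v$, then one may take $\kappa=1$ for every $T$, and the cost is polynomial in $T$.

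*Proof of Theorem 4.3.* After rescaling time and replacing $D$ by $D^3$, we may assume that $T=1$. Below, $C_1$ denotes constants that depend only on $\kappa$ and $p$.

*The discrete problem.* Let $A\ge1$, $\varrho\in(0,1]$, and $K\in\mathbb N$ satisfy $h:=1/K\le\varrho/(2A)$. Let $t_j=jh$, and let $\bar X_j$ be the Euler–Maruyama approximation of $X_{t_j}$ driven by $W$. Write $[y]_A=[y]_{-A}^A$.

The function $f_0(t,x,v)=f(t,x,v)-\kappa v$ is nonincreasing in $v$. Let $\tilde f(t,x,\cdot)$ be the piecewise linear interpolant of $[f_0(t,x,\cdot)]_A$ on $\varrho\mathbb Z$. It is nonincreasing and $2A/\varrho$-Lipschitz, and

$$\tilde f(t,x,v+\varrho)\le[f_0(t,x,v)]_A\le\tilde f(t,x,v-\varrho).\tag{21}$$

The maps

$$\phi_j(x,z)=(1+\kappa h)z+h\tilde f(t_j,x,z)$$

are therefore nondecreasing and $(1+\kappa h)$-Lipschitz in $z$. Let $\bar u$ solve the recursion of Setting 2.1 for the chain $(j,\bar X_j)$, the maps $\phi_j$, and the terminal value $[g]_A$. Then $|\bar u|\le2Ae^\kappa$.

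*Moment bounds.* The Burkholder–Davis–Gundy inequality, whose constants do not depend on $d$, and Gronwall's lemma give the standard estimates

$$\|X_s\|_r+\|\bar X_j\|_r\le C_{r,\kappa}D\quad(r\ge2),\qquad\|X_s-\bar X_j\|_2\le C_1Dh^{1/2}\quad(|s-t_j|\le h).\tag{22}$$

Put $Y_s=u(s,X_s)$ and $G_s=f(s,X_s,Y_s)$. Let $\mathbb E_j$ denote conditional expectation at time $t_j$, and let $\Gamma_j=\mathbb E_j[Y_{t_{j+1}}]$. By (22) and the growth hypothesis, $\|Y_s\|_2+\|G_s\|_2+\|Z_s\|_2\le D^{C_1}$. The martingale property gives

$$Y_{t_j}=\Gamma_j+\mathbb E_j\int_{t_j}^{t_{j+1}}G_s\,ds.\tag{23}$$

For $s\in[t_j,t_{j+1}]$ it follows that

$$\|Y_s-\Gamma_j\|_2\le\|Z_{t_{j+1}}-Z_{t_j}\|_2+2hD^{C_1}.$$

The increments of $Z$ are orthogonal, so the Cauchy–Schwarz inequality yields

$$\sum_j\int_{t_j}^{t_{j+1}}\mathbb E|Y_s-\Gamma_j|\,ds\le D^{C_1}h^{1/2}.\tag{24}$$

*The discretization error.* Let $\bar Y_j=\bar u(j,\bar X_j)$, $\varrho_j=2\varrho(1+\kappa h)^{K-j}$, and $\Delta_j=(\bar Y_j-Y_{t_j}-\varrho_j)^+$. Since $\phi_j$ is nondecreasing and $(1+\kappa h)$-Lipschitz,

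$$\bar Y_j\le\Gamma_j+\varrho_j+h\big(\kappa\Gamma_j+\tilde f(t_j,\bar X_j,\Gamma_j+2\varrho)\big)+(1+\kappa h)\mathbb E_j[\Delta_{j+1}].\tag{25}$$

Let $s\in[t_j,t_{j+1}]$. By (21) and monotonicity,

$$\tilde f(t_j,\bar X_j,\Gamma_j+2\varrho)\le[f_0(t_j,\bar X_j,Y_s)]_A+2A\,\mathbb 1_{\{|Y_s-\Gamma_j|>\varrho\}}.$$

We also have $|[y]_A-y|\le y^2/A$. Hence $\kappa\Gamma_j+\tilde f(t_j,\bar X_j,\Gamma_j+2\varrho)\le G_s+\mathcal R_s$, where

$$\mathcal R_s=\Big(\kappa+\frac{2A}{\varrho}\Big)|Y_s-\Gamma_j|+|f(t_j,\bar X_j,Y_s)-f(s,X_s,Y_s)|+\frac{|f_0(s,X_s,Y_s)|^2}{A}.$$

Integrate this inequality over $s$, apply $\mathbb E_j$, and use (23) and (25). This gives

$$\Delta_j\le(1+\kappa h)\mathbb E_j[\Delta_{j+1}]+\mathbb E_j\int_{t_j}^{t_{j+1}}\mathcal R_s\,ds.$$

Moreover, $\Delta_K\le|g(\bar X_K)-g(X_1)|+|g(X_1)|^2/A$. We iterate the recursion and estimate the resulting terms by (22), (24), and the Cauchy–Schwarz inequality. The same argument with the signs reversed bounds $Y_0-\bar Y_0$. We obtain

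$$|\bar u(0,x_0)-u(0,x_0)|\le2e^\kappa\varrho+D^{C_1}\big(A\varrho^{-1}h^{1/2}+A^{-1}\big).\tag{26}$$

*The cost.* With the constant $C_1$ from (26), choose rational $\varrho\in[\frac12,1]\cdot\varepsilon/(12e^\kappa)$ and $A\in[1,2]\cdot6D^{C_1}/\varepsilon$, and let

$$K=\big\lceil(6D^{C_1}A/(\varrho\varepsilon))^2\big\rceil.$$

Then $h\le\varrho/(2A)$, and the right-hand side of (26) is at most $\varepsilon/2$. Apply Theorem 4.1 with accuracy $\varepsilon/2$, with $B=2Ae^\kappa$, and with $\Lambda=1+\kappa h$, so that $\Lambda^K\le e^\kappa$.

One evaluation of $\phi_j$ takes two evaluations of $f$ and a bounded number of other operations. One transition of the chain takes $O(d^2)$ operations. Since $K$ and $B$ are bounded by powers of $D/\varepsilon$, so is the total cost. ∎

*Proof of Theorem 1.1.* Apply Theorem 4.3 with

$$x_0=0,\qquad\kappa=\max\{1,cT,c^2T\},\qquad p=\max\{1,c\},\qquad D=\max\{2,d,T,cd^c\}.$$

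By Itô's formula and (4), the process $Z$ is a local martingale. By (2) and the moment bounds for $\sup_t\|X_t\|$, it is dominated by an integrable random variable, so it is a martingale. The other hypotheses follow from (1)–(3). ∎
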